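\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vt}{\vartheta}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{Borel summability and exact resummation of the $1/n$ expansion of Hermitian matrix models in the multi-cut regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $1/n$ expansion of the partition function of a Hermitian matrix model with a regular polynomial potential is Borel summable in all but finitely many directions, for any number of cuts. The same holds for the generating functional of polynomial linear statistics and for the genus expansion at fixed filling fractions. For generic potentials we express the partition function exactly, at finite $n$, as a convergent series of Borel sums. In the one-cut case we prove the large genus formula predicted by Mari\~no, Schiappa and Weiss.
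\end{abstract}

\section{Introduction and main results}\label{s:1}

The object of this paper is the integral
\begin{equation}\label{Q}
Q_n[h]=\frac1{n!}\int_{\mathbb R^n}\prod_{i<j}(\lambda_i-\lambda_j)^2\prod_{i=1}^ne^{-nV(\lambda_i)+h(\lambda_i)}\,d\lambda_i .
\end{equation}
For $h=0$ it is the partition function of the Hermitian ($\beta=2$) matrix model with potential $V$, and $Q_n[h]/Q_n[0]$ is the generating functional of the linear statistic $\sum h(\lambda_i)$. Let $\rho$ be the equilibrium density, which maximizes
\[
\iint\log|\lambda-\mu|\,\rho(\lambda)\rho(\mu)\,d\lambda\, d\mu-(V,\rho),\qquad (V,\rho):=\int V\rho,
\]
among probability densities, and let $\mathcal E$ be the maximum. We assume that $V$ is regular in the usual sense.

\medskip\noindent\textbf{Condition C1.} \textit{$V$ is a real polynomial of even degree $d$ with positive leading coefficient. The support of $\rho$ is $\sigma=\bigcup_{\alpha=1}^q\sigma_\alpha$, where $\sigma_\alpha=[a_\alpha,b_\alpha]$ and $b_\alpha<a_{\alpha+1}$.}

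\medskip\noindent\textbf{Condition C2.} \textit{In the representation
\begin{equation}\label{y}
y(z):=V'(z)-2\int\frac{\rho(\lambda)d\lambda}{z-\lambda}=P(z)X^{1/2}(z),\qquad X(z)=\prod_{\alpha=1}^q(z-a_\alpha)(z-b_\alpha),
\end{equation}
the polynomial $P$ has no zeros on $\sigma$. The function $\phi=\int_{b_q}^zy\,dz$ has positive real part on $\mathbb R\setminus\sigma$.}

\medskip
Put $\mu_\alpha=\int_{\sigma_\alpha}\rho$, $\Omega_\alpha=\mu_{\alpha+1}+\dots+\mu_q$ and $\Omega=(\Omega_1,\dots,\Omega_{q-1})$. Shcherbina \cite{S} found the asymptotics of (\ref{Q}) and of its analogue for every $\beta>0$; see also \cite{BG2,CFWW}. In our case it reads
\begin{equation}\label{lead}
Q_n[h]=\cZ_n[h](1+o(1)),\qquad \cZ_n[h]=(2\pi)^nn^{-q/12}e^{n^2\mathcal E+n(h,\rho)}\,\Theta(n\Omega,h).
\end{equation}
Here $\Theta(\cdot,h)$ is a positive continuous function on $\mathbb T^{q-1}=(\mathbb R/\mathbb Z)^{q-1}$, the product of a Gaussian factor and a theta function. We use (\ref{lead}) only for $h=0$; for other $h$, (\ref{Theta}) below may serve as the definition of $\Theta$.

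The corrections to (\ref{lead}) are known to all orders, see \cite{APS,EM,BG1} for $q=1$ and \cite{BG2} for $q>1$. In the one-cut case they form the genus expansion, whose coefficients count maps on surfaces. Such series diverge in general. One therefore asks whether they can be summed, and how the sum is related to the integral.

Physics gives a detailed conjectural answer. The divergence should be governed by the tunnelling of eigenvalues to critical points of $\phi$ \cite{Da,MSW}. The series should be Borel summable away from the directions of the tunnelling actions. The integral should then be recovered from the theta function expansion of \cite{BDE,Ey} by adding instanton sectors \cite{Ma}, including those on the second sheet of $\phi$ \cite{MSS}. There is strong numerical evidence for this picture \cite{MSW,CSV}. Rigorous results concern models which can be evaluated in closed form \cite{PS} and double scaling limits described by Painlev\'e equations \cite{Ka}. For general spectral curves, factorial upper bounds on the coefficients were proved in \cite{BEG}. We know of no earlier proof of Borel summability for a non-Gaussian polynomial potential.

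To state the results, let $\Sigma$ be the two-sheeted surface of $X^{1/2}$ over $\mathbb C$. The function $\Re\phi$ is single-valued on $\Sigma$ and has opposite signs on the two sheets. Hence $\Sigma_+=\{\Re\phi>0\}$ projects injectively to $\mathbb C$. A \emph{trajectory of direction $\theta$} is a curve on $\Sigma$ along which $y\,dz\in e^{i\theta}\mathbb R_+$. A \emph{connection} is a trajectory from one zero of $y$ to another; its \emph{action} is $A=\int y\,dz$ and its length is $|A|$. Since $y^2$ is a polynomial, every trajectory ends at a zero of $y$ or tends to infinity, there are no geodesic loops, and two points of the plane are joined by exactly one geodesic of the metric $|y\,dz|$ (see \cite{St}). So there are finitely many connections. Let $\cP$ be the set of actions of the connections which start at an endpoint of $\sigma$. The directions $\arg A$, $A\in\cP$, are called \emph{singular}.

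For a formal series $\widehat f=\sum_{k\ge0}f_kN^{-k}$ define the Borel transform and the Borel sum by
\[
\widetilde f(\zeta)=\sum_{k\ge1}\frac{f_k\zeta^{k-1}}{(k-1)!},\qquad \cS_\theta\widehat f(N)=f_0+\int_0^{e^{i\theta}\infty}e^{-N\zeta}\widetilde f(\zeta)d\zeta .
\]
We call $\widehat f$ \emph{$\cP$-summable} if $\widetilde f$ converges near $0$, continues analytically to $\mathbb C\setminus\bigcup_{A\in\cP}A\cdot[1,\infty)$, and grows at most exponentially in every closed sector free of singular directions.

\begin{theorem}\label{t:1}
Let $V$ satisfy C1--C2, and let $h$ be a real polynomial of degree at most $d$. There is a formal series $\widehat F(N;\vt,h)=\sum_{k\ge1}f_k(\vt,h)N^{-k}$, with coefficients continuous in $\vt\in\mathbb T^{q-1}$, such that to all orders
\begin{equation}\label{exp}
\log\big(Q_n[h]/\cZ_n[h]\big)\sim\widehat F(n;n\Omega,h),\qquad n\to\infty .
\end{equation}
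This series is $\cP$-summable, uniformly in $\vt$.
\end{theorem}

Our main result turns (\ref{exp}) into an identity. Let $p_1,\dots,p_s$ be the points of $\Sigma_+$ lying over zeros of $P$. Fix a value $A_j$ of $\phi(p_j)$, so that $\Re A_j>0$.

\begin{theorem}\label{t:2}
In the setting of Theorem \ref{t:1}, assume that the zeros of $P$ are simple. Let $\theta\in(-\pi/2,\pi/2)$ be a direction in which there is no connection. Then there are integers $\nu_1,\dots,\nu_s$ and formal series $\widehat I_l(N;\vt,h)$ in $1/N$, $l\in\mathbb Z_{\ge0}^s$, Borel summable in the direction $\theta$, such that $\widehat I_0=1$ and for all $n\ge n_0(V,h,\theta)$
\begin{equation}\label{exact}
Q_n[h]=\cZ_n[h]\;e^{\cS_\theta\widehat F(n;n\Omega,h)}\sum_{l\in\mathbb Z_{\ge0}^s}\ \prod_{j=1}^s\Big(\nu_j^{l_j}e^{-nl_jA_j}n^{-l_j^2/2}\Big)\,\cS_\theta\widehat I_l(n;n\Omega,h).
\end{equation}
The sum converges absolutely. The $\nu_j$ are the intersection numbers in (\ref{nu}), and $\widehat I_l$ is the Laplace expansion of the integral (\ref{Il}).
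\end{theorem}

The Borel sums are taken in $N$ at fixed $\vt$, and are then evaluated at $N=n$, $\vt=n\Omega$. Proposition \ref{p:1} gives a version of (\ref{exact}) which allows multiple zeros of $P$.

\begin{remark}\rm
The terms with $l\ne0$ are needed even for convex $V$. For $V=\lambda^4/12$ we have $y=\frac13(z^2+2)\sqrt{z^2-4}$. The points $p_1,p_2$ lie on the second sheet over $\pm i\sqrt2$, and $|\nu_1|=|\nu_2|=1$. For $h=0$ and small $\theta>0$, formula (\ref{Kone}) shows that the sum in (\ref{exact}) equals
\[
1+\frac{3^{1/4}}{6\sqrt{2\pi n}}\,\frac{(-1)^n}{(2+\sqrt3)^n}\big(1+O(n^{-1})\big).
\]
\end{remark}

We turn to the genus expansion. Let $Q_{\bar n}$ be the part of $Q_n[0]$ coming from configurations with $n_\alpha$ eigenvalues in a small fixed neighbourhood of $\sigma_\alpha$, $\sum n_\alpha=n$. By \cite{BG2}, uniformly for $\bar n/n$ close to $\mu=(\mu_1,\dots,\mu_q)$,
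\begin{equation}\label{BG}
\log Q_{\bar n}\sim n\log2\pi-\frac q{12}\log n+\sum_{g\ge0}n^{2-2g}F_g(\bar n/n),
\end{equation}
where the $F_g$ are smooth and $F_0$ has its maximum $\mathcal E$ at $\mu$. We write $F_g=F_g(\mu)$. For quadratic $V$ and $g\ge2$ one has $F_g=F_g^*:=B_{2g}/(2g(2g-2))$, where $B_{2g}$ are the Bernoulli numbers.

\begin{theorem}\label{t:3}
Let $V$ satisfy C1--C2.

\noindent(i) The series $\sum_{g\ge2}F_gN^{2-2g}$ is $\cP$-summable.

\noindent(ii) Let $\sigma=[a,b]$ and $d>2$. Assume that the zeros of $P$ are simple and that $\Re\phi\ne0$ at each of them. Among the connections in $\Sigma_+$ from $a$ or $b$ to a zero of $P$, take all those of minimal length $L$. Let $A_\iota$ be their actions and $p_\iota$ their ends. Then, as $g\to\infty$,
\begin{equation}\label{MSW}
F_g-F_g^*=\frac{\Gamma(2g-\frac52)}{\pi}\Big(\sum_\iota c_\iota A_\iota^{5/2-2g}+O(g^{-1}L^{-2g})\Big),\qquad
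c_\iota=\frac{b-a}{4X(p_\iota)\sqrt{-2\pi y'(p_\iota)}} .
\end{equation}
The branch of the root is fixed by (\ref{c}); for a real connection $c_\iota>0$.
\end{theorem}

\begin{remark}\rm
Formula (\ref{MSW}) is the leading term of the prediction of \cite{MSW}. For $q=1$, the construction of $\widehat F$, its summability and the proof of (ii) use only that $P$ is a real polynomial, positive on $[a,b]$, and that $\int\rho=1$. The coefficients of $\widehat F$ are analytic in $a,b,P$. Hence these results also cover formal matrix integrals such as $V=\lambda^2/2-t\lambda^4/4$, $0<t<1/12$. In that case $F_g-F^*_g$ is the generating function of four-valent maps of genus $g$.
\end{remark}

Unlike (\ref{lead}), our results are restricted to $\beta=2$ and to polynomial $V$. We do not study the continuation of the Borel transforms to other sheets.

The proofs use a Riemann--Hilbert problem in which $N$ is complex and independent of $\vt$, and whose jumps lie on the trajectories issuing from the endpoints. This problem is solvable for $N$ in a half-plane, and it is unchanged when the trajectories are rotated. So its solution is a Borel sum. For integer $N$ it differs from the problem for orthogonal polynomials \cite{FIK} by an exponentially small jump on a cycle.

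Several ideas come from elsewhere. The parametrices are those of \cite{DKMVZ}. Our function $\tau$ is a tau function in the sense of Malgrange and Bertola \cite{Be}, and its variation leads to an integrable kernel as in \cite{IIKS}. Kapaev \cite{Ka} obtained large order asymptotics for Painlev\'e I by comparing Riemann--Hilbert problems with different Stokes data. Our contours are the spectral networks of \cite{GMN}; a related construction of conformal blocks and tau functions is given in \cite{HN}.

Sections \ref{s:2}, \ref{s:3} and \ref{s:4} contain the proofs of Theorems \ref{t:1}, \ref{t:2} and \ref{t:3}. Four lemmas stated in Section \ref{s:2} are proved in Section \ref{s:5}.

\section{Proof of Theorem \ref{t:1}}\label{s:2}

A holomorphic function $f(N)$, with values in a Banach space, has the \emph{Gevrey expansion} $\widehat f$ in a closed sector if there, for large $|N|$ and all $k$,
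\[
\Big\|f(N)-\sum_{j<k}f_jN^{-j}\Big\|\le C^{k+1}k!\,|N|^{-k}.
\]
Such expansions are preserved by products, by inversion near the identity and by composition with holomorphic functions. A function which is $O(e^{-c|N|})$ has Gevrey expansion $0$ (see \cite{Ba}).

Put $S_\theta=\{N:|\arg N+\theta|<\pi/2\}$. For a singular direction $\theta_0$, let $L(\theta_0)$ be the least modulus of the elements of $\cP$ with this argument. A family $f_\theta$, indexed by the nonsingular directions, is called \emph{consistent} if
\begin{itemize}
\item[(S1)] all $f_\theta$ have the same Gevrey expansion $\widehat f$, in every closed subsector of $S_\theta$;
\item[(S2)] $f_{\theta'}$ is an analytic continuation of $f_\theta$ when $\theta'$ is close to $\theta$;
\item[(S3)] for each singular $\theta_0$ and each $L<L(\theta_0)$, in closed subsectors of $S_{\theta_0}$,
\[
\Delta_{\theta_0}f:=f_{\theta_0+0}-f_{\theta_0-0}=O\big(e^{-L\Re(Ne^{i\theta_0})}\big).
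\]
\end{itemize}
Consistency is preserved by composition with holomorphic functions, by integration over a compact set of parameters on which the bounds are uniform, and by $f\mapsto\int_N^\infty(f-f_0-f_1/N')\,dN'$.

\begin{lemma}\label{l:1}
For a consistent family, $\widehat f$ is $\cP$-summable and $f_\theta=\cS_\theta\widehat f$. Moreover, for a fixed large $N_1$,
\begin{equation}\label{CH}
f_k=\frac1{2\pi i}\sum_{\theta_0}\int_{N_1e^{-i\theta_0}}^{\infty e^{-i\theta_0}}\Delta_{\theta_0}f(N)\,N^{k-1}dN+O(N_1^k).
\end{equation}
\end{lemma}

We now construct a consistent family. Let $E_{jk}$ be the $2\times2$ matrix units, $\Lambda=E_{11}-E_{22}$ and $J_0=E_{12}-E_{21}$. For a column $v$ put $v^\perp=(-v_2,v_1)$. Then $v^\perp w=\det(v,w)$, and $(Av)^\perp=v^\perp A^{-1}$ if $\det A=1$. For matrices and columns, a prime denotes the derivative in $z$.

Two kinds of parameters will occur:
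\begin{itemize}
\item[(a)] $\vt\in\mathbb T^{q-1}$, and $h$ is a real polynomial of degree at most $d$;
\item[(b)] $|\vt_\alpha|<1/4$, and $h$ equals an imaginary constant $ic_\alpha$ near each $\sigma_\alpha$.
\end{itemize}
The second kind is needed only in Section \ref{s:4}.

\begin{lemma}\label{l:2}
In both cases there is a unique matrix $M(z;\vt,h)$, holomorphic off $[a_1,b_q]$, with $M(\infty)=I$ and $M=O(|z-e|^{-1/4})$ at each endpoint $e$, such that
\[
M_+=M_-e^{h\Lambda/2}J_0e^{-h\Lambda/2}\ \text{ on }\sigma,\qquad M_+=M_-e^{-2\pi i\vt_\alpha\Lambda}\ \text{ on }(b_\alpha,a_{\alpha+1}).
\]
It has determinant $1$ and is analytic in the parameters.
\end{lemma}

Put $\vt_0=\vt_q=0$. Near an endpoint $e=b_\alpha$ or $e=a_{\alpha+1}$ define
\begin{equation}\label{f}
M_e=Me^{(h/2\pm\pi i\vt_\alpha)\Lambda}\quad(\pm\Im z>0),\qquad \xi=\int_e^zy\,dz,\qquad f=e^{-N\xi/2}m,
\end{equation}
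where $m$ is the first column of $M_e$. The matrix $M_e$ has no jump off the cut, and has the jump $J_0$ on it. We regard $\xi$ and $m$ as functions on the first sheet and continue them along paths in $\Sigma$. The sign of $m$ will not matter. Every branch of $m$ is proportional to the first column of $M$ on the first sheet, and to the second column on the second sheet. Every branch satisfies $|m|\le Ce^{C|z|^d}$ and $\xi\sim\pm V$ at infinity.

Three trajectories of direction $\theta$ leave each endpoint. We call them \emph{legs}. If $\theta$ is nonsingular, the $6q$ legs tend to infinity, and their projections meet only at the endpoints. Orient them outwards. Give weight $+1$ to the legs from the $b_\alpha$ and weight $-1$ to the legs from the $a_\alpha$, and call the resulting chain $\gamma_\theta$. Each leg carries the branch of $(\xi,m)$ continued from its own endpoint.

For $|\theta|<\pi/2$ the legs lie in $\Sigma_+$, and we also allow contours $\gamma=\gamma_\theta+\gamma^*$. Here $\gamma^*$ is a finite weighted sum of piecewise analytic curves in $\Sigma_+$. Each of them carries a branch of $(\xi,m)$, and both its ends run to infinity along trajectories. Integrals over $\gamma$ always include the weights. We take $N$ in a closed sector in which $\Re(N\xi)\ge c|N\xi|$ on $\gamma$. For $\gamma=\gamma_\theta$, this can be any closed subsector of $S_\theta$.

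The Riemann--Hilbert problem is to find $R(z)$, holomorphic off the projection of $\gamma$, such that
\begin{equation}\label{RH}
R_+=R_-(I+\nu ff^\perp)\ \text{ on a curve of weight }\nu,\qquad R(\infty)=I,\qquad RM\text{ is bounded}.
\end{equation}

\emph{Deformations.} Branches of $f$ at the same point of $\Sigma$ are proportional. So the corresponding matrices $I+\nu ff^\perp$ commute and fix $f$. Suppose that a curve is moved across a region in which $f$ is analytic and decays exponentially at infinity, and that no curve of the opposite sheet passes over this region. Multiplying $R$ there by $(I+\nu ff^\perp)^{\pm1}$, we get a solution for the new contour. The column $\psi:=Rf$ is simply continued analytically, and the expansion of $R$ at infinity does not change. The condition on the sheets always holds inside $\Sigma_+$. It also holds for a small rotation of a nonsingular $\theta$. Indeed, the regions swept by different legs then overlap only near infinity, where $\xi\sim\pm V$ and $\arg\xi\approx\theta$ determine the sheet.

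\begin{lemma}\label{l:3}
For large $|N|$, problem (\ref{RH}) has a unique solution. It has determinant $1$, is analytic in $N$, in the parameters and in the weights of $\gamma^*$, and has a differentiable asymptotic expansion in $1/z$. Outside any neighbourhood of the endpoints, $R$ and $R'$ have Gevrey expansions in $N$, uniformly in $z$ and on compact sets of parameters. The expansion $\widehat R=I+O(1/N)$ does not depend on $\gamma$, and its coefficients are rational in $z$, with poles only at the endpoints. Near $e$, the matrix $RM_ee^{-N\xi\Lambda/2}$ extends holomorphically from each sector to a neighbourhood of $e$.
\end{lemma}

Put
\begin{gather}\label{K}
K(x,x')=\frac{\det(\psi(x'),\psi(x))}{2\pi i(x-x')},\qquad K(x,x)=\frac{\det(\psi,\psi')}{2\pi i},\qquad H_\gamma(N)=-\int_\gamma\xi(x)K(x,x)dx,\\
\Pi=\tfrac12M\Lambda M^{-1},\qquad W=\tr(\Pi R^{-1}R').\notag
\end{gather}
The kernel $K$ is symmetric. By Cauchy's theorem, $H_\gamma$ is invariant under the deformations just described. Thus $H_\theta:=H_{\gamma_\theta}$ satisfies (S2).

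To check (S1), let $S=RM_e$ and $w=(S^{-1}S')_{11}$ in a small disc $U_e$ around $e$. The function $w$ is bounded, and it changes sign across the cut, as does $\xi$. By (\ref{RH}), its jump across a leg of weight $\nu$ is $-2\pi i\nu K(x,x)$ for a leg on the first sheet, and the opposite for a leg on the second sheet. Hence $\oint_{\partial U_e}\xi w\,dz=2\pi i\int_{\gamma\cap U_e}\xi K\,dx$. The function $\xi(w-W)=\xi(M_e^{-1}M_e')_{11}$ is single-valued and bounded, so it is holomorphic in $U_e$. Outside the discs, $K(x,x)$ is exponentially small. Therefore
\begin{equation}\label{Hexp}
H_\gamma=-\sum_e\frac1{2\pi i}\oint_{\partial U_e}\xi W\,dz+O(e^{-c|N|}).
\end{equation}
By Lemma \ref{l:3}, $H_\gamma$ has a Gevrey expansion $\kappa N^{-1}+O(N^{-2})$ which does not depend on $\gamma$. Here $\kappa=\kappa(\vt,h)$.

\begin{lemma}\label{l:4}
The family $H_\theta$ satisfies (S3), uniformly on compact sets of parameters.
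\end{lemma}

Define, integrating along a ray,
\begin{equation}\label{tau}
\log\tau_\gamma(N;\vt,h)=-\int_N^\infty\big(H_\gamma(N')-\kappa/N'\big)dN',
\end{equation}
and let $\widehat F$ be the expansion of $\log\tau_\gamma$. The family $\log\tau_{\gamma_\theta}$ is consistent. By Lemma \ref{l:1}, $\widehat F$ is $\cP$-summable and
\begin{equation}\label{sum}
\log\tau_{\gamma_\theta}=\cS_\theta\widehat F .
\end{equation}
It remains to prove (\ref{exp}). This follows from Proposition \ref{p:1} below, in which the determinant is $1+O(e^{-cn})$. $\square$

\section{Proof of Theorem \ref{t:2}}\label{s:3}

In this section the parameters are of kind (a), $|\theta|<\pi/2$ is nonsingular, and $\gamma=\gamma_\theta+\gamma^*$. We write $K_\theta$ for the kernel of the problem on $\gamma_\theta$ alone, and $\langle u\rangle$ for the coefficient of $1/z$ in the expansion of $u$ at infinity. On the first sheet
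\[
\phi=V-2G+\ell,\qquad G(z)=\int\log(z-\lambda)\rho(\lambda)d\lambda,\qquad \ell-(V,\rho)=2\mathcal E .
\]
Near $e=b_\alpha$ or $a_{\alpha+1}$ we have $\xi=\phi\pm2\pi i\Omega_\alpha$ for $\pm\Im z>0$, with $\Omega_0=1$ and $\Omega_q=0$.

\begin{lemma}\label{l:5}
(i) $\tau_\gamma=\tau_{\gamma_\theta}\det(1+K_\theta)_{\gamma^*}$, where the last factor is the Fredholm determinant on $\gamma^*$.

\noindent(ii) $\kappa$ does not depend on $h$, and $\partial_t\log\tau_\gamma(N;\vt,th)=\langle hW\rangle$.

\noindent(iii) Let $\eta(N)=\langle(RM)_{12}\rangle$ for the parameters $(\vt,-V)$. Then $\eta(\infty)\neq0$, $\kappa(\vt+\Omega)=\kappa(\vt)$, and for large real $N$
\[
\frac{\eta(N)}{\eta(\infty)}=\Big(1+\frac1N\Big)^{\kappa}\,\frac{\tau_\gamma(N+1;\vt+\Omega,0)}{\tau_\gamma(N;\vt,-V)} .
\]
\end{lemma}

\textit{Proof.} In each case we check the derivative of the identity in $N$. This is enough, because $\tau_\gamma\to1$, $R\to I$ and $W\to0$ as $N\to\infty$. The traceless matrix $B=\partial_NR\,R^{-1}$ is bounded at the endpoints, vanishes at infinity, and has the jump $-\nu\xi\psi\psi^\perp$. Hence
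\begin{equation}\label{B}
B(z)=\frac1{2\pi i}\int_\gamma\frac{\xi(x)\psi(x)\psi(x)^\perp}{z-x}dx .
\end{equation}

(i) Multiply the weights of $\gamma^*$ by $u\in[0,1]$. As above, $\partial_uR\,R^{-1}=\frac1{2\pi i}\int_{\gamma^*}\psi\psi^\perp(x-z)^{-1}dx$. Substituting this and (\ref{B}) in (\ref{K}), we get
\begin{align*}
\partial_uK(x,x')&=-\int_{\gamma^*}K(x,z)K(z,x')dz,\\
\partial_NK(x,x)&=-\xi(x)K(x,x)+\int_{\gamma_\theta+u\gamma^*}\xi(z)K(x,z)^2dz .
\end{align*}
It follows that $\partial_uH=\partial_N\int_{\gamma^*}K(x,x)dx$, so $\partial_u\log\tau=\int_{\gamma^*}K(x,x)dx$. On $\gamma^*$, Lemma \ref{l:3} gives $|K(x,x')|\le Ce^{-c|N|(1+|x|^d+|x'|^d)}$. The first equation therefore has the unique solution $K=K_\theta(1+uK_\theta)^{-1}$. Its trace is $\partial_u\log\det(1+uK_\theta)$.

(ii) The jumps of $\mathsf M=Me^{th\Lambda/2}$ do not depend on $t$. So $C_0=\partial_t\mathsf M\,\mathsf M^{-1}$ is entire, and $\partial_tf=C_0f$ for every branch of $f$. Consequently
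\[
C=\partial_t(R\mathsf M)(R\mathsf M)^{-1}=\partial_tR\,R^{-1}+RC_0R^{-1}
\]
has no jumps and is bounded at the endpoints. Since $C=hR\Pi R^{-1}+O(1/z)$, it is a polynomial, and $\partial_t\psi=C\psi$. Using (\ref{B}) and $\partial_N(R^{-1}R')=R^{-1}B'R$, we obtain
\begin{equation}\label{tH}
\partial_tH=-\frac1{2\pi i}\int_\gamma\xi\,\psi^\perp C'\psi\,dx=-\langle\tr C'B\rangle=\langle\tr CB'\rangle=\langle h\tr(R\Pi R^{-1}B')\rangle=\partial_N\langle hW\rangle .
\end{equation}
The right side is $O(N^{-2})$, so $\partial_t\kappa=0$.

(iii) Let the index $1$ refer to $(N+1,\vt+\Omega,0)$ and the index $0$ to $(N,\vt,-V)$. The matrices $M_1e^{-\phi\Lambda/2}$ and $M_0e^{-V\Lambda/2}$ have the same jumps, so $T_\infty=M_1e^{(G-\ell/2)\Lambda}M_0^{-1}$ is entire. By (\ref{f}), $f_1=\pm T_\infty f_0$ at each endpoint, and hence on all of $\gamma$. Thus
\[
T=R_1T_\infty R_0^{-1}=R_1M_1\,e^{(G-\ell/2)\Lambda}(R_0M_0)^{-1}
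\]
is entire, $\det T=1$, and $\psi_1=\pm T\psi_0$. The expansion at infinity gives
\[
T=\begin{pmatrix}e^{-\ell/2}z+\mathrm{const}&-e^{-\ell/2}\eta\\ e^{\ell/2}/\eta&0\end{pmatrix},\qquad T^{-1}T'=-\eta^{-1}E_{21}.
\]
In particular $\eta\ne0$, and the same argument for $T_\infty$ shows that $\eta(\infty)\ne0$. If $v$ is the upper entry of $\psi_0$, then $K_1(x,x)-K_0(x,x)=-v^2/(2\pi i\eta)$. On the other hand, (\ref{B}) gives $\partial_N\eta=\frac1{2\pi i}\int_\gamma\xi v^2dx$. Hence $H_1-H_0=\partial_N\log\eta=O(N^{-2})$, which proves both remaining assertions. $\square$

\medskip
We now relate (\ref{RH}) to the matrix model. Let $Y$ be the solution of the problem of \cite{FIK} for the weight $e^{-nV+h}$. It has the jump $I+e^{-nV+h}E_{12}$ on $\mathbb R$, and $Yz^{-n\Lambda}\to I$ at infinity. We use two standard facts:
\begin{equation}\label{OP}
(Y^{-1}Y')_{11}=\mathbf E\sum_{i=1}^n\frac1{z-\lambda_i},\qquad -2\pi i\,\langle(Yz^{-n\Lambda})_{12}\rangle=\frac{D_{n+1}}{D_n}.
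\end{equation}
Here $\mathbf E$ is the expectation defined by the integrand of (\ref{Q}), and $D_k$ is the Hankel determinant of size $k$ of the weight, so that $D_n=Q_n[h]$.

As in \cite{DKMVZ}, pass to $e^{-n\ell\Lambda/2}Ye^{-n(G-\ell/2)\Lambda}$, open a thin lens around each cut, and multiply on the right by $M(z;n\Omega,h)^{-1}$. The resulting matrix has the jumps
\[
I+e^{h-n\phi}ME_{12}M^{-1}\ \text{ on }\mathbb R\setminus\sigma,\qquad I+e^{n\phi-h}ME_{21}M^{-1}\ \text{ on the lips of the lenses},
\]
with all curves oriented from left to right. For $N=n$ and $\vt=n\Omega$, all branches of $ff^\perp$ agree. They equal $e^{h-n\phi}ME_{12}M^{-1}$ on the first sheet and $-e^{n\phi-h}ME_{21}M^{-1}$ on the second, where $\phi$ has its first-sheet value.

So we have solved (\ref{RH}) for the chain $\gamma^{0}$ which consists of $\mathbb R\setminus\sigma$ on the first sheet, with weight $1$, and of the lips on the second sheet, with weight $-1$. By C2 this chain lies in $\Sigma_+$. At an endpoint, each of the three sectors of $\Sigma_+$ contains one leg and one arc of $\gamma^0$, with the same weight when both are oriented outwards. Hence $\gamma^0-\gamma_\theta$ can be pushed off the endpoints within $\Sigma_+$. From now on $\gamma^*$ denotes the resulting cycle, with a fixed branch of $(\xi,m)$ on each of its curves. By uniqueness, the expansion of $Y$ at infinity is
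\begin{equation}\label{YR}
Y\sim e^{n\ell\Lambda/2}RM\,e^{n(G-\ell/2)\Lambda},
\end{equation}
where $R$ solves (\ref{RH}) for $\gamma=\gamma_\theta+\gamma^*$.

We shall use the following consequence of the recurrence of rotations of the torus.
\begin{itemize}
\item[(R)] Let $O\subset\mathbb T^{q-1}$ be open, and let $u$ be continuous on $O$. If $u(n\Omega)\to0$ as $n\to\infty$ with $n\Omega\in O$, then $u(n\Omega)=0$ for every $n\ge0$ with $n\Omega\in O$.
\end{itemize}

\begin{proposition}\label{p:1}
Under the assumptions of Theorem \ref{t:1}, for nonsingular $\theta\in(-\pi/2,\pi/2)$ and all large $n$,
\[
Q_n[h]=\cZ_n[h]\,e^{\cS_\theta\widehat F(n;n\Omega,h)}\det(1+K_\theta)_{\gamma^*},
\]
where $K_\theta$ is taken at $N=n$, $\vt=n\Omega$.
\end{proposition}

\textit{Proof.} By (\ref{sum}) and Lemma \ref{l:5}(i), we must show that $r_n[h]:=Q_n[h]/(\cZ_n[h]\tau_\gamma(n;n\Omega,h))$ equals $1$. By (\ref{OP}) and (\ref{YR}),
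\[
\partial_t\log Q_n[th]=n(h,\rho)+\langle h(M^{-1}M')_{11}\rangle+\langle hW\rangle .
\]
Since $W=O(1/n)$, the factor $\Theta$ in (\ref{lead}) is given by
\begin{equation}\label{Theta}
\Theta(\vt,h)=\Theta(\vt,0)\exp\int_0^1\frac{dt}{2\pi i}\oint h\,(M^{-1}M')_{11}(z;\vt,th)\,dz,
\end{equation}
where the contour surrounds $\sigma$. Lemma \ref{l:5}(ii) now shows that $r_n[h]=r_n[0]=:r_n$. In particular this holds for $h=-V$.

For the weight $e^{-(n+1)V}$, the second formula in (\ref{OP}) reads
\[
Q_{n+1}[0]/Q_n[-V]=-2\pi ie^{n\ell}\eta(n).
\]
Insert Lemma \ref{l:5}(iii) and use $\ell-(V,\rho)=2\mathcal E$. All factors exponential in $n$ cancel, and we find
\[
r_{n+1}/r_n=(1+1/n)^{\kappa+q/12}\,\mathcal D(n\Omega).
\]
Here $\mathcal D$ is continuous on the torus, and $\kappa=\kappa(n\Omega)$ does not depend on $n$. By (\ref{lead}), $r_n\to1$. So $\mathcal D(n\Omega)\to1$, and (R) gives $\mathcal D(n\Omega)=1$. Thus $r_n$ is a constant multiple of $n^{\kappa+q/12}$ and tends to $1$. Hence $r_n=1$. $\square$

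\medskip
To finish the proof of Theorem \ref{t:2}, we expand the determinant. Two trajectories of direction $\theta$ leave $p_j$. They tend to infinity and together form a curve $\gamma_j\subset\Sigma_+$, which we orient in either way. The two trajectories which arrive at $p_j$ form a curve $\gamma_j^\vee$. Its part in $\Sigma_+$ has finite length, because $\Re\phi$ increases along it at the rate $\cos\theta$. After a small deformation, $\gamma^*$ meets the curves $\gamma_j^\vee$ transversally, at finitely many points.

Move all other points of $\gamma^*$ forward along their trajectories. They stay in $\Sigma_+$, tend to infinity, and sweep out finitely many regions in which $f$ decays. At an intersection point with $\gamma_j^\vee$, the sides of the two adjacent regions cancel as far as $p_j$, and then form $\pm\gamma_j$. Hence $\gamma^*$ can be deformed to
\begin{equation}\label{nu}
\sum_j\nu_j\gamma_j,\qquad \nu_j=\text{the intersection number of $\gamma^*$ with }\gamma_j^\vee,
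\end{equation}
where $\gamma_j^\vee$ is oriented so that this number is $1$ for $\gamma_j$ itself.

At $N=n$, $\vt=n\Omega$, the integrands of the Fredholm series of $K_\theta$ are single-valued and holomorphic in each variable on $\Sigma_+$. Therefore $\det(1+K_\theta)_{\gamma^*}=\sum_l\prod_j\nu_j^{l_j}\,\mathcal I_l(n)$, where
\begin{equation}\label{Il}
\mathcal I_l(N)=\frac1{l_1!\cdots l_s!}\int_{\gamma_1^{l_1}\times\dots\times\gamma_s^{l_s}}\det\big(K_\theta(x_i,x_k)\big)_{i,k=1}^{|l|}\,dx_1\cdots dx_{|l|}.
\end{equation}
On $\gamma_j$ we choose a branch with $\xi(p_j)=A_j$. Hadamard's inequality gives $|\mathcal I_l(n)|\le C^{|l|}|l|^{|l|/2}/\prod l_j!$, so the series converges absolutely.

It remains to identify $\mathcal I_l$ as a Borel sum. On $\gamma_j$ use the coordinate $t\in e^{i\theta/2}\mathbb R$ defined by $\xi=A_j+t^2/2$. Then
\[
\mathcal I_l(N)=e^{-N\sum l_jA_j}\int e^{-N\sum t_i^2/2}\,\Phi(t,N)\,dt .
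\]
By Lemma \ref{l:3}, for $N$ in a closed subsector of $S_\theta$ we have $|\Phi|\le Ce^{C|t|^2}$. In a fixed complex neighbourhood of $t=0$, $\Phi$ is holomorphic and has a uniform Gevrey expansion in $N$. Its coefficient of $t^\alpha N^{-k}$ is thus at most $C^{|\alpha|+k+1}k!$, and the remainders obey the same bounds. Integration of $t^\alpha$ contributes a factor of at most $C^{|\alpha|+1}(|\alpha|/2)!\,|N|^{-(|\alpha|+|l|)/2}$, and vanishes for odd $|\alpha|$. The region away from $t=0$ contributes $O(e^{-c|N|})$. So $N^{|l|/2}$ times the last integral has a Gevrey expansion.

The determinant in (\ref{Il}) is divisible by $(t_i-t_k)^2$ whenever $x_i$ and $x_k$ lie on the same $\gamma_j$. Hence
\[
I_l(N):=N^{\sum l_j^2/2}e^{N\sum l_jA_j}\mathcal I_l(N)
\]
has a Gevrey expansion $\widehat I_l$ in nonnegative powers of $1/N$.

Finally, rotate $\theta$ slightly, moving the legs and the curves $\gamma_j$ together. There are still no connections in the new directions, so this continues $I_l$ analytically, with the same expansion, to a sector of opening greater than $\pi$. By Watson's theorem \cite{Ba}, $I_l=\cS_\theta\widehat I_l$. The domain of holomorphy of $I_l$ does not depend on $l$, so all the Laplace integrals converge in a common half-plane. This proves (\ref{exact}). $\square$

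\section{Proof of Theorem \ref{t:3}}\label{s:4}

(i) We extract $Q_{\bar n}$ by a Fourier transform. Take parameters of kind (b), and extend $h=h_c$ to a bounded smooth function on $\mathbb R$. We first show that (\ref{exp}) remains true, uniformly in $c\in[-\pi,\pi]^q$ and $|\vt_\alpha|\le1/8$, with $\Theta$ given by (\ref{Theta}).

Let $\langle\cdot\rangle$ now denote $\frac1{2\pi i}\oint$ over small loops around the cuts. The matrix $C$ in the proof of Lemma \ref{l:5}(ii) is holomorphic inside these loops. The difference $C-hR\Pi R^{-1}=\partial_t(RM)(RM)^{-1}$ has an expansion in $1/N$ whose coefficients are holomorphic off $\sigma$ and are $O(1/z)$. The parts of $\gamma$ away from the endpoints contribute exponentially little to $H$ and to $B$. Hence (\ref{tH}) holds for the expansions in $1/N$, that is, $\partial_t\widehat F(N;\vt,th)=\langle h\widehat W\rangle$.

On the other hand, the transformations of Section \ref{s:3} for the weight $e^{-nV+th}$ lead to a problem with the same local parametrices and with exponentially small jumps elsewhere. It is solvable, so $Q_n[th]\neq0$, and its solution has the expansion $\widehat R$. By (\ref{OP}),
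\[
\partial_t\log Q_n[th]\sim n(h,\rho)+\langle h(M^{-1}M')_{11}\rangle+\langle h\widehat W\rangle .
\]
Integration in $t$ proves the claim.

For $\vt=n\Omega$ close to $0$ on the torus, let $\bar n$ be the integer vector nearest to $n\mu$. Then $x=\bar n-n\mu$ is a linear function of $\vt$. Configurations with an eigenvalue away from $\sigma$ are exponentially unlikely, so
\[
Q_{\bar n}\sim(2\pi)^nn^{-q/12}e^{n^2\mathcal E}\int_{[-\pi,\pi]^q}e^{-ic\cdot x}\,\Theta(\vt,h_c)\,e^{\widehat F(n;\vt,h_c)}\frac{dc}{(2\pi)^q}.
\]
Taylor expansion of (\ref{BG}) at $\mu$ gives a second expansion of $Q_{\bar n}$, also with coefficients continuous in $\vt$. Applying (R) order by order, we see that the two agree at $\vt=0$:
\[
\exp\sum_{g\ge1}F_gN^{2-2g}=\int_{[-\pi,\pi]^q}\Theta(0,h_c)\,e^{\widehat F(N;0,h_c)}\frac{dc}{(2\pi)^q}.
\]
By Section \ref{s:2}, the right side is the expansion of a consistent family, and its constant term $e^{F_1}$ is not zero. Lemma \ref{l:1}, applied to the logarithm, proves (i).

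\medskip
(ii) Now $q=1$, $h=0$ and $\widehat F=\sum_{g\ge2}F_gN^{2-2g}$. We compute the jumps of $\log\tau_{\gamma_\theta}$ and apply (\ref{CH}). Since $\widehat F$ is even, opposite directions contribute equally. So it is enough to consider $-\pi/2<\theta_0\le\pi/2$.

\emph{The directions $|\theta_0|<\pi/2$.} Here $m=(\cosh u,i\sinh u)^T$ with $u=\frac14\log\frac{z-b}{z-a}$. Hence, away from the endpoints,
\begin{equation}\label{Kone}
K_\theta(x,x)=e^{-N\xi}\Big(\frac{b-a}{8\pi X(x)}+O(N^{-1})\Big).
\end{equation}
Take $N$ on the ray $\arg N=-\theta_0$ and a small $\varepsilon>0$, and consider the cycle $\gamma^*=\gamma_{\theta_0+\varepsilon}-\gamma_{\theta_0-\varepsilon}$ in $\Sigma_+$. For each leg of direction $\theta_0$, push the corresponding part of $\gamma^*$ outwards in the sector $|\arg\xi-\theta_0|\le\varepsilon$.

If the leg is not a connection, this part disappears. If it is a connection longer than $L$, we can achieve $\Re(e^{-i\theta_0}\xi)\ge L+\delta$ on it, for some $\delta>0$. If it is one of the shortest connections, we obtain a curve $\gamma_\iota$ which crosses $p_\iota$ in the direction of steepest descent, and on which $\Re(e^{-i\theta_0}\xi)>L$ elsewhere. With the orientation and weight inherited from $\gamma^*$, Laplace's method gives
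\begin{equation}\label{c}
\frac{b-a}{8\pi}\int_{\gamma_\iota}\frac{e^{-N\xi}}{X(x)}\,dx=i\,c_\iota N^{-1/2}e^{-NA_\iota}\big(1+O(N^{-1})\big).
\end{equation}
By Lemma \ref{l:5}(i) and (\ref{Kone}),
\begin{equation}\label{jump}
\Delta_{\theta_0}\log\tau=\log\det(1+K_{\theta_0-\varepsilon})_{\gamma^*}=i\sum_{\arg A_\iota=\theta_0}c_\iota N^{-1/2}e^{-NA_\iota}+O\big(|N|^{-3/2}e^{-L|N|}\big).
\end{equation}

\emph{The direction $\pi/2$.} We claim that the jump here does not depend on $V$. The legs of this direction lie in $\{\Re\phi=0\}$, so they meet no zeros of $P$. One leg from each endpoint runs along $\sigma$. The other four, which we call outer, tend to infinity. Two of them lie on each sheet. As $\theta\to\pi/2\mp0$, a leg of the first type runs along one side of $\sigma$ and then follows the adjacent outer leg of the other endpoint. For $\theta<\pi/2$ this outer leg is on the second sheet, and for $\theta>\pi/2$ it is on the first.

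Deform the two contours to these limiting positions, and let $J^<$ and $J^>$ be the jumps of $S=RM$. Put $\omega=e^{-2\pi iN}$. On the outer legs the jumps are triangular. Where two legs have merged, their exponents $\xi$ differ by $2\pi i$ and their weights are opposite, so the off-diagonal entry is multiplied by $1-\omega$. This affects the lower triangular jumps of $J^<$ and the upper triangular jumps of $J^>$. On $\sigma$, with $v=e^{N\phi_+}$ and $w=\omega/v$,
\begin{align*}
J^<&=(I+wE_{21})J_0(I+vE_{21})=\begin{pmatrix}v&1\\ \omega-1&w\end{pmatrix},\\
J^>&=(I-vE_{12})J_0(I-wE_{12})=\begin{pmatrix}v&1-\omega\\-1&w\end{pmatrix}.
\end{align*}
Thus $J^>=DJ^<D^{-1}$ everywhere, with $D=(1-\omega)^{\Lambda/2}$. By uniqueness, $S^>=DS^<D^{-1}$.

Call a term \emph{universal} if it has the form $\int_\sigma U(N,\phi_+)\,d\phi_+$ with $U$ independent of $V$. As $\phi_+$ runs from $-2\pi i$ to $0$, such a term does not depend on $V$. Put $Z=S^{-1}S'$. On a single leg with jump $J$, the integrand of $H$ equals $\frac1{2\pi i}\tr(Z_-\,\partial_NJ\,J^{-1})$. When two curves with jumps $J_1,J_2$ are merged into one with jump $J_1J_2$, the sum of the two traces exceeds the new trace by $\tr(J_1^{-1}J_1'\,\partial_NJ_2\,J_2^{-1})$. This term vanishes on the outer legs and is universal on $\sigma$. So, up to universal terms,
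\[
H^{\lessgtr}=\frac1{2\pi i}\int\tr\big(Z^{\lessgtr}_-\,\partial_NJ^{\lessgtr}(J^{\lessgtr})^{-1}\big)dz .
\]
With $J=J^<$ and $Z=Z^<$, the difference of these two integrals is $\frac1{4\pi i}\partial_N\log(1-\omega)$ times
\[
\int\tr\big(Z_-(\Lambda-J\Lambda J^{-1})\big)dz=\int\tr\Lambda(Z_--Z_+)\,dz+\int\tr\Lambda J^{-1}J'\,dz .
\]
The first integral on the right is zero, because $Z$ is bounded and is $O(z^{-2})$ at infinity. The second is universal. This proves the claim.

Apply (\ref{CH}) to the difference of $\log\tau$ for $V$ and for a quadratic potential. The latter has no singular directions other than $\pm\pi/2$, and there the jumps cancel. Inserting (\ref{jump}) with $k=2g-2$, and doubling the result, we obtain (\ref{MSW}). $\square$

\section{Auxiliary results}\label{s:5}

\textit{Proof of Lemma \ref{l:1}.} By (S1) and (S2), the functions $f_\theta$ with $\theta$ between two consecutive singular directions define one function in a sector of opening greater than $\pi$, with Gevrey expansion $\widehat f$. By Watson's theorem \cite{Ba}, $\widetilde f$ continues with exponential growth between these directions, and $f_\theta=\cS_\theta\widehat f$.

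The rays $\arg N=-\theta_0$ cut the region $|N|>N_1$ into sectors. On each sector take the corresponding $f_\theta$. This gives a bounded sectionally holomorphic function with jumps $\Delta_{\theta_0}f$. Expanding its Cauchy representation at infinity, we get (\ref{CH}). Hence, up to an entire function,
\[
\widetilde f(\zeta)=\frac1{2\pi i}\sum_{\theta_0}\int^{\infty e^{-i\theta_0}}\Delta_{\theta_0}f(N)\,e^{N\zeta}dN .
\]
By (S3), we may rotate the ray of integration within $S_{\theta_0}$. This continues the corresponding term to the complement of $e^{i\theta_0}[L(\theta_0),\infty)$. $\square$

\medskip
\textit{Proof of Lemma \ref{l:2}.} Consider rows $\mathbf m=(m_1,m_2)$ which have the required jumps and endpoint behaviour and are bounded at infinity. Placing $m_1$ on the first sheet and $m_2$ on the second identifies them with the sections of a line bundle on the compactification of $\Sigma$, which has genus $q-1$. The degree of this bundle does not depend on the parameters. It equals $q$: for $\vt=0$ and $h=0$, the section $(\cosh u,-i\sinh u)$ with $u=\frac14\sum\log\frac{z-b_\alpha}{z-a_\alpha}$ has $q$ zeros. By the Riemann--Roch theorem, the space of sections has dimension at least $2$.

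Suppose that $\mathbf m(\infty)=0$. In case (a), the function $m_1(z)\overline{m_2(\bar z)}$ is $O(z^{-2})$ and has no jumps off $\sigma$. Its jump on $\sigma$ is $-e^{-h}|m_{2-}|^2-e^h|m_{1-}|^2$. The integral of this jump is zero, so $\mathbf m=0$. In case (b), Cauchy's theorem gives $\int_{\mathbb R}\mathbf m_+\mathbf m_-^*=0$. Hence $\int\mathbf m_-(J+J^*)\mathbf m_-^*=0$, where $J$ is the jump matrix. The matrix $J+J^*$ vanishes on $\sigma$ and is positive off $\sigma$, so again $\mathbf m=0$.

Thus evaluation at infinity is an isomorphism onto $\mathbb C^2$, which gives existence and uniqueness. The bundles form a holomorphic family with a constant number of sections, so $M$ is analytic in the parameters. Finally, $\det M$ has no jumps and only removable singularities, so it equals $1$. $\square$

\medskip
\textit{Proof of Lemma \ref{l:3}.} The determinant of a solution, and the ratio of two solutions, are entire and tend to $1$ and $I$ respectively. This gives uniqueness.

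Let $e=b_\alpha$. The left endpoints reduce to this case by $z\to-z$ and conjugation by $\Lambda$. In a small disc $U_e$ write $\xi=\frac43\zeta^{3/2}$ with $\zeta$ conformal. Then
\[
M_e=E(z)\,\zeta^{-\Lambda/4}U,\qquad U=\frac1{\sqrt2}\begin{pmatrix}1&i\\i&1\end{pmatrix},
\]
where $E$ is holomorphic and $\det E=1$.

The standard Airy matrix $\Psi(Z)$ of \cite{DKMVZ} is bounded near $0$. With all rays oriented from left to right, it has the jump $I+E_{12}$ on $\mathbb R_+$, the jump $I+E_{21}$ on $\arg Z=\pm2\pi/3$, and the jump $J_0$ on $\mathbb R_-$. It has the form
\[
\Psi(Z)=Z^{-\Lambda/4}U\mathcal A(Z)e^{-\frac23Z^{3/2}\Lambda},
\]
where $\mathcal A=I+O(Z^{-3/2})$ has a Gevrey expansion in $Z^{-3/2}$. Its pieces are entire, and this expansion remains valid when the rays are rotated by an angle smaller than $\pi/3$; see the error bounds for Airy functions in \cite{Ol}.

Fix a branch of $N^{1/6}$ and put $Z=N^{2/3}\zeta$. In the $Z$-plane, the legs are the rays $\arg Z=0,\pm2\pi/3$ rotated by $\frac23(\theta+\arg N)$, an angle of modulus less than $\pi/3$. Therefore
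\[
\mathsf P_e=E\,N^{\Lambda/6}\,\big(Z^{-\Lambda/4}U\mathcal A(Z)U^{-1}Z^{\Lambda/4}\big)\,N^{-\Lambda/6}E^{-1}
\]
has exactly the jumps (\ref{RH}) in $U_e$, and $\mathsf P_eM$ is bounded. On $\partial U_e$ it has a Gevrey expansion $I+\sum_{k\ge1}(N\xi)^{-k}M_e\mathcal A_kM_e^{-1}$ with constant matrices $\mathcal A_k$. The coefficients are meromorphic in $U_e$ and do not depend on $\theta$.

Replace $R$ by $R\mathsf P_e^{-1}$ in each disc. The new problem has the jumps $\mathsf P_e^{\pm1}$ on the circles. Elsewhere its jumps are $I+O(e^{-c|N|(1+|z|^d)})$. The contour is a finite union of Lipschitz curves, so its Cauchy operator is bounded on $L^2$. For large $|N|$ the associated singular integral equation is solved by a Neumann series. Its solution is a holomorphic function of the jump, and so inherits the Gevrey expansion and the analytic dependence on the parameters. The formal solution involves only the circles, which gives the stated properties of $\widehat R$.

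The Cauchy integral yields the expansions of $R$ and $R'$ at points whose distance from the contour is at least $c(1+|z|)$. To treat any other point $z$ away from the endpoints, shrink the discs and move the curves out of the disc of radius $c(1+|z|)$ around $z$. For small $c$ these curves lie on one sheet, so this is an admissible deformation, and it changes $R$ by an exponentially small factor. The same argument gives the expansion in $1/z$. The last assertion follows from the form of $\mathsf P_e$. $\square$

\medskip
\textit{Proof of Lemma \ref{l:4}.} Fix $L<L''<L'<L(\theta_0)$ and a closed subsector of $S_{\theta_0}$, and put $\delta=e^{-L\Re(Ne^{i\theta_0})}$. Choose $\varepsilon$ so small that $|e^{-N\xi}|\le\delta^{1+c}$ when $|\xi|\ge L''$ and $|\arg\xi-\theta_0|\le\varepsilon$. Let $R^\pm$ be the solutions for the directions $\theta_0\pm\varepsilon$.

To each leg attach the truncated sector $\{|\arg\xi-\theta_0|<\varepsilon,\ |\xi|<L'\}$. For small $\varepsilon$ it projects injectively to the plane. Two such sectors can overlap only if they start from the two ends of one connection. On the overlap we then have $\xi_1+\xi_2=A$ with $\arg A=\theta_0$ and $|A|\ge L(\theta_0)$. Hence the two branches of $f$ satisfy
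\begin{equation}\label{ov}
|f_1|^2|f_2|^2=O(\delta^{1+c}).
\end{equation}

In each truncated sector, multiply $R^+$ by the factor $(I+\nu ff^\perp)^{\pm1}$ which moves the leg from one side to the other. On overlaps take the factors in any fixed order. Call the result $R^+\mathcal U$, and put $T=R^+\mathcal U(R^-)^{-1}$.

The matrix $T$ is holomorphic near the endpoints. It has jumps only on the parts of the legs with $|\xi|\ge L'$, on the arcs $|\xi|=L'$, and on the sides of the overlaps, where the jump is a commutator. By the choice of $\varepsilon$ and by (\ref{ov}), all these jumps are $I+O(\delta)$, with exponential decay at infinity. They are piecewise analytic. As in the proof of Lemma \ref{l:3}, we get $T=I+O(\delta)$ and $T'=O(|N|\delta)$ on the middle rays $\arg\xi=\theta_0$, $|\xi|\le L''$.

In $H_{\theta_0\pm\varepsilon}$, replace the initial part of each leg by the middle ray up to $|\xi|=L''$, followed by an arc. The arcs and the remaining parts of the legs contribute $O(|N|\delta)$. On a middle ray, $R^+f=TR^-\mathcal U^{-1}f$. Outside the overlaps $\mathcal U^{-1}f=f$, and on an overlap $\mathcal U^{-1}f_1=f_1+O(|f_2|^2|f_1|)$. The columns $\psi$ and $\psi'$ are bounded there by a power of $|N|$. Together with (\ref{ov}), this shows that the two densities $K(x,x)$ differ by $O(|N|^C\delta)$. Hence $\Delta_{\theta_0}H=O(|N|^C\delta)$. Since $L<L(\theta_0)$ is arbitrary, (S3) follows. $\square$

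\begin{thebibliography}{99}
\small
\bibitem{APS} S.~Albeverio, L.~Pastur, M.~Shcherbina, On the $1/n$ expansion for some unitary invariant ensembles of random matrices, Commun. Math. Phys. 224 (2001).
\bibitem{Ba} W.~Balser, Formal Power Series and Linear Systems of Meromorphic Ordinary Differential Equations, Springer, 2000.
\bibitem{Be} M.~Bertola, The dependence on the monodromy data of the isomonodromic tau function, Commun. Math. Phys. 294 (2010).
\bibitem{BDE} G.~Bonnet, F.~David, B.~Eynard, Breakdown of universality in multi-cut matrix models, J. Phys. A 33 (2000).
\bibitem{BEG} G.~Borot, B.~Eynard, A.~Giacchetto, The factorial growth of topological recursion, preprint (2024).
\bibitem{BG1} G.~Borot, A.~Guionnet, Asymptotic expansion of $\beta$ matrix models in the one-cut regime, Commun. Math. Phys. 317 (2013).
\bibitem{BG2} G.~Borot, A.~Guionnet, Asymptotic expansion of matrix models in the multi-cut regime, Forum Math. Sigma 12 (2024).
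\bibitem{CFWW} C.~Charlier, B.~Fahs, C.~Webb, M.~D.~Wong, Asymptotics of Hankel determinants with a multi-cut regular potential and Fisher--Hartwig singularities, Mem. Amer. Math. Soc. (2025).
\bibitem{CSV} R.~Couso-Santamar\'ia, R.~Schiappa, R.~Vaz, Finite $N$ from resurgent large $N$, Ann. Physics 356 (2015).
\bibitem{Da} F.~David, Phases of the large-$N$ matrix model and non-perturbative effects in 2D gravity, Nucl. Phys. B 348 (1991).
\bibitem{DKMVZ} P.~Deift, T.~Kriecherbauer, K.~McLaughlin, S.~Venakides, X.~Zhou, Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights and applications to universality questions in random matrix theory, Comm. Pure Appl. Math. 52 (1999).
\bibitem{EM} N.~Ercolani, K.~McLaughlin, Asymptotics of the partition function for random matrices via Riemann--Hilbert techniques and applications to graphical enumeration, Int. Math. Res. Not. (2003).
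\bibitem{Ey} B.~Eynard, Large $N$ expansion of convergent matrix integrals, holomorphic anomalies, and background independence, JHEP (2009).
\bibitem{FIK} A.~Fokas, A.~Its, A.~Kitaev, The isomonodromy approach to matrix models in 2D quantum gravity, Commun. Math. Phys. 147 (1992).
\bibitem{GMN} D.~Gaiotto, G.~Moore, A.~Neitzke, Spectral networks, Ann. Henri Poincar\'e 14 (2013).
\bibitem{HN} Q.~Hao, A.~Neitzke, A new construction of $c=1$ Virasoro blocks, preprint (2024).
\bibitem{IIKS} A.~Its, A.~Izergin, V.~Korepin, N.~Slavnov, Differential equations for quantum correlation functions, Int. J. Mod. Phys. B 4 (1990).
\bibitem{Ka} A.~Kapaev, Quasi-linear Stokes phenomenon for the Painlev\'e first equation, J. Phys. A 37 (2004).
\bibitem{Ma} M.~Mari\~no, Nonperturbative effects and nonperturbative definitions in matrix models and topological strings, JHEP (2008).
\bibitem{MSS} M.~Mari\~no, R.~Schiappa, M.~Schwick, New instantons for matrix models, preprint (2022).
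\bibitem{MSW} M.~Mari\~no, R.~Schiappa, M.~Weiss, Nonperturbative effects and the large-order behavior of matrix models and topological strings, Commun. Number Theory Phys. 2 (2008).
\bibitem{Ol} F.~Olver, Asymptotics and Special Functions, Academic Press, 1974.
\bibitem{PS} S.~Pasquetti, R.~Schiappa, Borel and Stokes nonperturbative phenomena in topological string theory and $c=1$ matrix models, Ann. Henri Poincar\'e 11 (2010).
\bibitem{S} M.~Shcherbina, Fluctuations of linear eigenvalue statistics of $\beta$ matrix models in the multi-cut regime, J. Stat. Phys. 151 (2013).
\bibitem{St} K.~Strebel, Quadratic Differentials, Springer, 1984.
\end{thebibliography}

\end{document}
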